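\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\A{\mathbb A}
\def\G{\mathbb G}\def\F{\mathbb F}
\def\bA{\mathbf A}\def\bO{\mathbf O}
\def\cX{\mathcal X}\def\cB{\mathcal B}\def\cV{\mathcal V}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fz{\mathfrak z}\def\fo{\mathfrak o}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Lie}{Lie}

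\begin{document}

\title[Tate--Shafarevich sets of wildly ramified groups]
{Tate--Shafarevich sets of wildly ramified groups over semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over a non-archimedean local field of any
characteristic. We prove that for every connected reductive group over $F$, the obstruction to
the local-global principle with respect to the points of the closed fibre of a model is finite.
No assumption is made on the ramification of the group or on the residue characteristic.
In positive characteristic we also exhibit a form of $\G_a$ for which the obstruction is
uncountable. For finite residue fields, this answers the finiteness question of
Harbater--Hartmann--Krashen about this obstruction, positively for connected reductive groups
and negatively in general. The main step is a compactness theorem for two-dimensional adeles,
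obtained by minimising a convex volume function on a Bruhat--Tits building.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a non-archimedean local field, with ring of integers $T$, uniformiser $t$ and finite
residue field $k$ of characteristic $p$. As in Harbater--Hartmann--Krashen \cite{HHK}, fix

\smallskip
\begin{tabular}{lll}
$F$   &=& a one-variable function field over $K$ (a \emph{semi-global} field),\\
$\cX$ &=& a normal projective model of $F$ over $T$, with closed fibre $X$,\\
$F_P$ &=& fraction field of $\widehat{\mathcal O}_{\cX,P}$, for a closed or generic point $P\in X$,\\
$G$   &=& a smooth affine algebraic group over $F$.
\end{tabular}

\begin{definition}
The \emph{Tate--Shafarevich set} of $G$ with respect to $X$ is
$$
  \Sha_X(F,G)\>=\>\ker\Bigl(H^1(F,G)\longrightarrow\prod_{P\in X}H^1(F_P,G)\Bigr).
$$
\end{definition}

This set is computed in \cite{HHK}, and shown to be finite, when all components of $G$ are
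rational varieties. The Guiding Question of that paper asks whether the obstruction is finite
without the rationality assumption. We prove:

\begin{main}[Finiteness]\label{A}
If $G/F$ is connected reductive, then $\Sha_X(F,G)$ is finite. More generally, every fibre of
the map $H^1(F,G)\to\prod_{P\in X}H^1(F_P,G)$ is finite.
\end{main}

\begin{main}[Unipotent groups]\label{B}
Let $K=\F_p(\!(t)\!)$, $F=K(x)$, $\cX=\P^1_T$ and $q=p^2$. The subgroup
$$
  G:\quad u+t\,u^q+(x+x^{q+p+1})\,v^q=0
$$
of $\G_a^2$ is a form of $\G_a$, and $\Sha_X(F,G)$ is uncountable.
\end{main}

\begin{example}
Take $F=\F_p(\!(t)\!)(x)$, and let $F'/F$ be the cyclic extension $y^p-t^{p-1}y=x$.
At the generic point of the closed fibre of $\P^1_T$ its residue extension is the
inseparable extension $\F_p(x^{1/p})/\F_p(x)$. No finite extension of $K$ removes this
ramification. Theorem~\ref{A} applies to all reductive groups whose splitting field
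contains $F'$, such as the norm one tori of Galois extensions containing $F'$.
\end{example}

\begin{remark}
The set $\Sha_X(F,G)$ is contained in the set $\Sha(F,G)$ defined by all discrete valuations
of $F$, and the two agree in several cases \cite[\S8]{HHK}. We do not prove that the larger
set is finite. Our argument also gives no explicit bound for $|\Sha_X(F,G)|$, nor a bound
that is uniform in $\cX$.
\end{remark}

\section{History and overview}

\subsection{Earlier work}

Over a global field, the Tate--Shafarevich set of every linear algebraic group is finite. This
is due to Borel--Serre \cite{BS} for number fields, and was completed by Conrad \cite{Con} for
function fields. Theorem~\ref{B} shows that Conrad's theorem does not carry over to semi-global
fields. For an infinite unipotent example over the function field of a curve over a
\emph{global} field, see Zhang \cite{Zh}.

Over semi-global fields, Colliot-Th\'el\`ene--Parimala--Suresh \cite{CPS} showed that the
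local-global principle can fail for connected non-rational groups. The papers
\cite{Tori,Const} study the obstruction for tori and reductive groups defined over $T$.
They allow any residue field, and \cite{Tori} gives tori with infinite obstruction, so
Theorem~\ref{A} needs some hypothesis on $k$. For tori and $p$-adic $K$, Theorem~\ref{A} follows
from the duality theorem of Harari--Szamuely \cite{HS}; see also Rapinchuk--Rapinchuk \cite{RR}
for groups with toric identity component in characteristic $0$. For arbitrary reductive groups,
Gille--Parimala \cite{GP} developed patching near the identity and applied it to twisted flag
varieties. We use their method in \S\ref{spatch}.

\subsection{Adeles along the closed fibre}\label{ssadele}

By Weil restriction (Lemma~\ref{P1}), Theorem~\ref{A} reduces to $F=K(x)$ and $\cX=\P^1_T$.
In this case, let $P$ run over the closed points of $X=\P^1_k$, and write

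\smallskip
\begin{tabular}{lll}
$E$   &=& $t$-adic completion of $F$, with ring of integers $O_E$ and residue field $k(x)$,\\
$R_P$ &=& $\widehat{\mathcal O}_{\cX,P}$, so that $F_P=\Frac R_P$,\\
$E_P$ &=& $t$-adic completion of $F_P$, with ring of integers $O_P$,\\
$\bO$ &=& ring of those $(a_P)\in\prod_P O_P$ such that, for each $N$,\\
      & & $a_P\in R_P+t^NO_P$ for almost all $P$,\\
$\bA$ &=& $\bO[1/t]$, which contains $E$ diagonally.
\end{tabular}

\smallskip\noindent
Thus $\bO/t^N$ is the restricted product of the rings $O_P/t^N$ with respect to the profinite
subrings $R_P/t^N$, which we declare open. It is locally compact, and $\bO/t$ is the usual adele
ring of $k(x)$. Give $\bO=\varprojlim\bO/t^N$ the limit topology.

A set of matrices over $\bA$ is \emph{bounded} if its entries lie in $t^{-c}\bO$ for some $c$.
\emph{Compact} sets and \emph{convergent} sequences are always understood to be bounded, with
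the topology taken from $t^{-c}\bO$. We apply these terms to $G(\bA)$ through a closed embedding
$G\subset\SL_n$. Products and inverses of compact sets are compact.

For a field $E'\supset E$, let $G(E')^\natural$ be the normal subgroup of $G(E')$ generated by
the $E'$-points of the split tori of $G_{E'}$. Call $g\in\prod_PG(E_P)$ \emph{finitely supported}
if $g_P=1$ for almost all $P$.

\begin{main}[Compactness]\label{C}
Let $G/E$ be connected reductive, and let $g_1,g_2,\dots\in\prod_PG(E_P)$ be finitely supported.
After passing to a subsequence, there are $\gamma_n\in G(E)$ and finitely supported
$r_n\in\prod_PG(E_P)^\natural$ such that $\gamma_nr_ng_n$ converges in $G(\bA)$.
\end{main}

Every element of $\Sha_X(F,G)$ is glued from a finitely supported $g$. In \S\ref{spatch} we show
that the factors $r_n$ do not change the torsor, and that adelically close gluing data give
isomorphic torsors. Theorem~\ref{A} follows.

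\subsection{The volume function}

To prove Theorem~\ref{C} we pass to a Galois extension $L/E$ that splits $G$. An adele
$g\in G(\bA)$ assigns a volume to each lattice in a representation of $G_L$. This defines a
convex, Galois invariant function $\mu_g$ on the building of $G_L$ (\S\ref{svol}).
If $G$ is anisotropic, the points that are almost fixed by Galois form a bounded set, so $\mu_g$
nearly attains a minimum there. Reduction theory at such a point puts $g$ into a fixed compact
set modulo $G(L)$, and we then descend from $L$ to $E$ (\S\ref{sred}).
Only buildings of split groups are used, and this is why the ramification of $L/E$ plays no role.

Several ingredients have precedents. Improving a bundle by changing its lattice along the closed
fibre is Langton's idea \cite{Lan}. Submodularity of volumes is the basis of the reduction theory
of Stuhler and Grayson \cite{Gra}, and reduction theory for split loop groups goes back to
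Garland \cite{Gar}. The passage from submodular to convex functions is that of Lov\'asz and
Murota \cite[Ch.~7]{Mur}.

\section{The volume function}\label{svol}

In \S\S\ref{svol}--\ref{sred}, $G\subset\SL_n$ is a connected reductive group over $E$, and

\smallskip
\begin{tabular}{lll}
$S$    &=& maximal split central torus of $G$,\\
$L$    &=& finite Galois extension of $E$ that splits $G$, with group $\Gamma$,\\
$O_L$  &=& its ring of integers, with uniformiser $\varpi$ and $tO_L=\varpi^eO_L$,\\
$\ell$ &=& residue field of $L$, a global function field,\\
$\A_\ell$ &=& adele ring of $\ell$, with integral adeles $\prod_w\fo_w$,\\
$\bO_L,\ \bA_L$ &=& $\bO\otimes_{O_E}O_L$ and $\bA\otimes_EL$.
\end{tabular}

\smallskip\noindent
We have $\bO_L/\varpi=\A_\ell$. Each $O_P\otimes O_L$ is a product, over the places $w|P$ of
$\ell$, of complete discrete valuation rings $O_w$ with uniformiser $\varpi$ and residue
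field $\ell_w$. Put $L_w=\Frac O_w$. Then $\bO_L=\bA_L\cap\prod_wO_w$.

\subsection{The building}

We use standard Bruhat--Tits theory for the split group $G_L$ \cite{BT}. Let
$\cB=\cB_{\rm red}\times\fz$ be its extended building, where $\fz$ is the real cocharacter space
of the centre. Fix a split maximal torus $A\subset G_L$ and a Chevalley basis, and identify the
apartment of $A$ with $\fa=X_*(A)\otimes\R$.

Choose a finite set $\Xi$ of characters of $G_L$ that spans the character group and is stable
under $\Gamma$ and inversion. Let $V'$ be the representation of $G$ over $E$ with
$V'_L=\bigoplus_{\theta\in\Xi}Le_\theta$ and $\sigma e_\theta=e_{\sigma\theta}$, where $G_L$
acts on $e_\theta$ by $\theta$. Put $V=\Lie G\oplus V'$. The Chevalley basis and the $e_\theta$
form a basis $e_1,\dots,e_d$ of $V_L$, with $A$-weights $\nu_1,\dots,\nu_d$. The lattices
$$
  V_{y,r}\>=\>\bigoplus_i\varpi^{\lceil r-\nu_i(y)\rceil}O_L\,e_i\qquad(y\in\fa,\ r\in\R)
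$$
extend to a $G(L)\rtimes\Gamma$-equivariant family indexed by $y\in\cB$. On $\Lie G_L$ this is
the Moy--Prasad filtration.

The positive definite form $(y,y')=\sum_i\nu_i(y)\nu_i(y')$ makes $\cB$ a complete CAT(0) space,
on which $G(L)\rtimes\Gamma$ acts by isometries. The action of $G(L)$ is cocompact, and a subset
of $G(L)$ is bounded if and only if it moves a given point a bounded distance. We have
$\fz^\Gamma=X_*(S)\otimes\R$, and orthogonal decompositions
$$
  \cB=\cB'\times\fz^\Gamma,\qquad \fa=\fa'\oplus\fz^\Gamma.
$$

By an \emph{alcove} we mean the product of a closed alcove of $\cB_{\rm red}$ with $\fz$.
Fix an alcove $\fc\subset\fa$, with Iwahori group scheme $I$. Each face of $\fc$ has a parahoric
group scheme $J$, whose reductive quotient $\bar J$ is split over $\ell$, and $I$ is the preimage
of a Borel subgroup of $\bar J$. The same objects describe the buildings over the fields $L_w$.

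The map $J(\bO_L)\to\bar J(\A_\ell)$ is a continuous surjection of Polish groups. It is therefore
open, and every compact subset of the target is the image of a compact set. Fix a compact
$C_J\subset J(\bO_L)$ with image $\prod_w\bar J(\fo_w)$. For $J=I$ we get a map
$$
  I(\bO_L)\longrightarrow A(\A_\ell),\qquad b\mapsto\bar b,
$$
whose kernel we denote by $I^+(\bO_L)$. Define $\xi(b)\in\fa$ by
$\nu(\xi(b))=\log|\nu(\bar b)|$ for all $\nu\in X^*(A)$, where $|\cdot|$ is the idele norm.

\begin{lemma}[Iwasawa decomposition]\label{iwasawa}
For every bounded $B\subset G(\bA_L)$ there is a compact $C\subset G(\bA_L)$ with
$B\subset I(\bO_L)\,C$.
\end{lemma}

\begin{proof}
Let $J$ correspond to a codimension one face of $\fc$. Over $L_w$, the alcoves containing this
face are parametrised by $\P^1(\ell_w)=\P^1(\fo_w)$, on which $\bar J(\fo_w)$ acts transitively.
So for any choice of such alcoves $\fc_w$, one for each $w$, some $z\in C_J$ has
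$z_w\fc=\fc_w$ for all $w$.

For $g\in B$, join $\fc$ to $g_w^{-1}\fc$ by a gallery of bounded length. Allowing repeated
alcoves, we can take all these galleries to have one type $(J_1,\dots,J_m)$, independent of $g$
and $w$. Going along them step by step gives $z\in C_{J_1}\cdots C_{J_m}$ such that every
$g_wz_w$ stabilises $\fc$.

The stabiliser of $\fc$ in $G(L_w)$ is a union of cosets $I(O_w)\omega$, with representatives
$\omega\in G(L)$ that do not depend on $w$. By boundedness, only finitely many of them occur.
Hence $gz\in I(\bO_L)\cdot(\omega_w)_w$, with all $\omega_w$ in a fixed finite set. Such families
$(\omega_w)_w$ form a compact subset of $G(\bA_L)$. Indeed, the idempotents of $\A_\ell$ form a
compact set, and they lift uniquely and continuously to $\bO_L$.
\end{proof}

\subsection{Volumes}

For an $O_E$-module $M$, write $M_\bO=M\otimes_{O_E}\bO$. If $M$ has finite length, then $M_\bO$
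is locally compact, and $M$ is discrete and cocompact in it. Give $M_\bO$ the Haar measure for
which $M$ has covolume $1$. These measures are compatible with short exact sequences.

Choose an $E$-basis of $V_L$ that is permuted by $\Gamma$. Let $\cV\subset V\otimes\bA_L$ be its
span over the ring $\bA\cap\prod_PR_P[1/t]$. Then $\cV$ is stable under $\Gamma$ and $t^{\pm1}$.
For $g\in G(\bA_L)$ and $O_L$-lattices $\Lambda'\subset\Lambda$ in $V_L$, put
\begin{align*}
  H_g(\Lambda/\Lambda')&=\text{image of }g\cV\cap\Lambda_\bO\text{ in }(\Lambda/\Lambda')_\bO,\\
  \chi_g(\Lambda/\Lambda')&=\log\operatorname{vol}H_g(\Lambda/\Lambda').
\end{align*}
The group $H_g(\Lambda/\Lambda')$ is compact and open. Indeed, $\cV$ induces a compact open
subgroup on each $(t^{-c}\bO/t^c\bO)^{\dim_E V_L}$, and for large $c$ the map $g^{-1}$ identifies
$(\Lambda/\Lambda')_\bO$ with a quotient of two closed subgroups of this group.

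As $\chi_g$ is additive in towers, we can write
$\chi_g(\Lambda/\Lambda')=\chi_g(\Lambda)-\chi_g(\Lambda')$, with $\chi_g$ normalised to vanish
on a fixed $\Gamma$-stable lattice.

\begin{lemma}\label{chi}
Let $g\in G(\bA_L)$.
\begin{enumerate}
\item $\chi_g(\Lambda+\Lambda')+\chi_g(\Lambda\cap\Lambda')\ge\chi_g(\Lambda)+\chi_g(\Lambda')$
for all lattices $\Lambda,\Lambda'$.
\item $\chi_g(\Lambda/t\Lambda)$ does not depend on $\Lambda$.
\item $\chi_{hg}(h\Lambda/h\Lambda')=\chi_g(\Lambda/\Lambda')$ for $h\in G(L)$.
If $g\in G(\bA)$, then $\chi_g(\sigma\Lambda)=\chi_g(\Lambda)$ for $\sigma\in\Gamma$.
\item $\chi_g$ is bounded above on the set of lattices lying between two given ones.
\item For fixed $\Lambda'\subset\Lambda$, the function $z\mapsto\chi_z(\Lambda/\Lambda')$ is
bounded on every compact $C\subset G(\bA_L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The isomorphism $\Lambda/(\Lambda\cap\Lambda')\to(\Lambda+\Lambda')/\Lambda'$ preserves the
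measures, and maps the first group $H_g$ into the second.

(2), (3) The maps $t$, $h$ and $\sigma$ preserve $V_L$, and hence the measures. Also
$tg\cV=g\cV$, and $\sigma(g\cV)=g\cV$ when $g\in G(\bA)$. This gives (3), and also
$\chi_g(t\Lambda/t\Lambda')=\chi_g(\Lambda/\Lambda')$, which is equivalent to (2).

(4) For $\Lambda'\subset\Lambda\subset\Lambda''$, the volume of $H_g(\Lambda/\Lambda')$ is at
most the order of its intersection with $\Lambda/\Lambda'$. This intersection lies in the finite
group $H_g(\Lambda''/\Lambda')\cap(\Lambda''/\Lambda')$.

(5) Take $c$ large. For $z\in C$, the group $H_z(\Lambda/\Lambda')$ lies in the image of
$C\cdot(\cV\cap t^{-c}\Lambda_\bO)$ modulo $\Lambda'_\bO$, which is compact. This gives the upper
bound. The subgroup $(\cV\cap t^{-c}\Lambda_\bO)+t^c\Lambda'_\bO$ is open in $t^{-c}\Lambda_\bO$.
By compactness, it contains $C^{-1}\mathcal N$ for some neighbourhood $\mathcal N$ of $0$ in
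$\Lambda_\bO$. So every $H_z(\Lambda/\Lambda')$ contains the image of $\mathcal N$, which gives
the lower bound.
\end{proof}

\begin{definition}[Volume function]
For $g\in G(\bA_L)$ and $y\in\cB$, put
$$
  \mu_g(y)\>=\>-\frac1e\int_0^e\chi_g(V_{y,r})\,dr.
$$
\end{definition}

\begin{proposition}\label{convex}
The function $\mu_g$ is convex, and bounded below on bounded subsets of $\cB$.
For $h\in G(L)$, the difference $\mu_{hg}(hy)-\mu_g(y)$ does not depend on $y$.
If $g\in G(\bA)$, then $\mu_g$ is $\Gamma$-invariant.
\end{proposition}

\begin{proof}
All claims except convexity follow from Lemma~\ref{chi}(3),(4). Every geodesic lies in a
$G(L)$-translate of $\fa$, so it suffices to prove convexity on $\fa$, for all $g$.
For $m\in\Z^d$, put
$$
  \phi(m)=-\frac1e\sum_{j=0}^{e-1}\chi_g\Bigl(\bigoplus_i\varpi^{m_i+j}O_Le_i\Bigr).
$$
By Lemma~\ref{chi}(1),(2), $\phi$ is submodular and $\phi(m+\mathbf 1)-\phi(m)$ is constant,
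where $\mathbf 1=(1,\dots,1)$. We have $\mu_g(y)=\hat\phi(-\nu_1(y),\dots,-\nu_d(y))$, with
$$
  \hat\phi(s)=\int_0^1\phi(\lceil s+r\mathbf 1\rceil)\,dr\qquad(s\in\R^d).
$$
The function $\hat\phi$ is continuous. Let $\epsilon_i$ be the standard basis of $\Z^d$. Away from
the hyperplanes $s_i-s_j\in\Z$,
$$
  \partial\hat\phi/\partial s_i=\phi(m+\epsilon_i)-\phi(m),
$$
where $m$ is the value of $\lceil s+r\mathbf 1\rceil$ just before its $i$th coordinate jumps.
The right-hand side only depends on $m$ modulo $\Z\mathbf 1$, so $\hat\phi$ is affine on each
region cut out by the hyperplanes. When $s_i$ increases across one hyperplane $s_i-s_j\in\Z$,
the order of the $i$th and $j$th jumps is reversed. So the derivative changes from
$\phi(m+\epsilon_j+\epsilon_i)-\phi(m+\epsilon_j)$ to $\phi(m+\epsilon_i)-\phi(m)$, for some $m$.
By submodularity it does not decrease. Thus $\hat\phi$ is convex across every wall, and hence
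convex.
\end{proof}

\begin{lemma}[Slope on an alcove]\label{slope}
Let $C\subset G(\bA_L)$ be compact and $Y\subset\fc$ bounded. For $b\in I(\bO_L)$, $z\in C$ and
$y,y'\in Y$,
$$
  \mu_{bz}(y')-\mu_{bz}(y)\>=\>-(y'-y,\>\xi(b))+O(1),
$$
where the error is bounded in terms of $C$ and $Y$ only.
\end{lemma}

\begin{proof}
The lattices $V_{y,r}$ with $y\in Y$ and $0\le r\le e$ are finite in number and $I$-stable. Fix an
$I$-stable lattice $\Lambda'=\bigoplus\varpi^{m_i'}O_Le_i$ inside all of them, and let
$\Lambda=\bigoplus\varpi^{m_i}O_Le_i$ be one of them. Then
$H_{bz}(\Lambda/\Lambda')=b\,H_z(\Lambda/\Lambda')$.

Write $b=au$ with $a\in A(\bO_L)$ and $u\in I^+(\bO_L)$. A $p$-power of $u$ acts trivially on
$(\Lambda/\Lambda')_\bO$, so $u$ preserves the measure. The element $a$ multiplies it by
$\prod_i|\nu_i(\bar b)|^{m_i'-m_i}$. By Lemma~\ref{chi}(5),
$$
  \chi_{bz}(\Lambda/\Lambda')=\sum_i(m_i'-m_i)\,\nu_i(\xi(b))+O(1).
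$$
Now put $m_i=\lceil r-\nu_i(y)\rceil$. Its average over $0\le r\le e$ is $\frac{e+1}2-\nu_i(y)$,
and the formula follows.
\end{proof}

\section{Reduction theory}\label{sred}

We use the following theorem of Harder \cite{Har}; see also \cite{Spr}. For a split reductive
group $\bar J$ over $\ell$ with a Borel subgroup $\bar B$, there is a constant $c_0$ such that
\begin{equation}\label{harder}
  \bar J(\A_\ell)=\bar J(\ell)\cdot
  \bigl\{b\in\bar B(\A_\ell)\bigm|\log|\alpha(b)|\ge-c_0\text{ for all simple }\alpha\bigr\}
  \cdot\prod_w\bar J(\fo_w).
\end{equation}

View $S(O_\infty)$ as a subgroup of $G(\bA)$ supported at the point $P=\infty$.

\begin{proposition}\label{key}
Suppose $G$ has no proper parabolic subgroup over $E$, and let $B\subset G(\bA)$ be bounded.
There are a bounded set $B'\subset G(L)$ and a compact set $C\subset G(\bA_L)$ such that
$$
  B\>\subset\>S(O_\infty)\cdot B'\cdot C.
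$$
\end{proposition}

\begin{proof}
Let $g\in B$. All bounds and all compact sets below are independent of $g$.

\smallskip\noindent\emph{Step 1. Almost fixed points.}
Choose a $\Gamma$-fixed point $y_0\in\cB'$. Suppose $y\in\cB'$ has $d(y,\sigma y)\le1$ for all
$\sigma\in\Gamma$. It is at bounded distance from $hy_0$ for some $h\in G(L)$, and then the
elements $h^{-1}\sigma(h)$ are bounded. By Lemma~\ref{bounded}(2), $h$ is bounded modulo $S(E)$.
As $S(E)$ acts by translations along $\fz^\Gamma$, we get $d(y,y_0)\le\rho$ for a constant $\rho$.

\smallskip\noindent\emph{Step 2. A near minimum.}
Let $D$ be the diameter of an alcove of $\cB_{\rm red}$. Consider the closed ball in $\cB'$ with
centre $y_0$ and radius $\rho+D+1$. Let $Y$ be the set of its points where $\mu_g$ is within $1$ of
its infimum over the ball. By Proposition~\ref{convex}, $Y$ is non-empty, convex and
$\Gamma$-stable. Pick $y\in Y$ with $d(y_0,y)^2\le d(y_0,Y)^2+\frac14$. The midpoint of $y$ and
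$\sigma y$ is in $Y$, so the CAT(0) inequality gives
$$
  d(y_0,Y)^2\>\le\>d(y_0,y)^2-\tfrac14\,d(y,\sigma y)^2.
$$
Therefore $d(y,\sigma y)\le1$, and $d(y,y_0)\le\rho$ by Step 1. In particular,
\begin{equation}\label{near}
  \mu_g(y')\ge\mu_g(y)-1\qquad\text{for all }y'\in\cB'\text{ with }d(y',y)\le D+1.
\end{equation}

From now on we do not need the Galois action, and we allow ourselves to multiply $g$ on the left
by bounded elements of $G(L)$. The subgroup generated by the root groups is transitive on alcoves
and acts trivially on $\fz$. Translating both $g$ and $y$ by a bounded element of it, we may
assume that $y\in\fc$. This preserves \eqref{near}.

By Lemma~\ref{iwasawa}, $g=bz$ with $b\in I(\bO_L)$ and $z$ in a compact set. By
Lemma~\ref{slope}, $\mu_g$ is affine up to $O(1)$ on bounded parts of $\fc$. An affine function on a
polytope attains its minimum at a vertex. So there is a point $v\in\fc$, which projects to a
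vertex of $\cB_{\rm red}$ and has the same $\fz$-coordinate as $y$, such that
$\mu_g(v)\le\mu_g(y)+O(1)$. By \eqref{near},
\begin{equation}\label{vertex}
  \mu_g(y')\ge\mu_g(v)-O(1)\qquad\text{for all }y'\in\cB'\text{ with }d(y',v)\le1.
\end{equation}

\smallskip\noindent\emph{Step 3. Bounding the slope.}
Let $J$ be the parahoric of $v$, and $\bar B\subset\bar J$ the image of $I$. Apply \eqref{harder}
to the image of $b$ in $\bar J(\A_\ell)$, and lift the outer factors to $J(O_L)$ and $C_J$. After
multiplying $g$ on the left by an element of $J(O_L)$, we get a new decomposition $g=bz$, with
$b\in I(\bO_L)$ and $z$ in a compact set, such that $\xi=\xi(b)$ satisfies
$$
  \alpha(\xi)\ge-c_0\qquad\text{for all simple roots $\alpha$ of }(\bar J,\bar B).
$$
As $J(O_L)$ fixes $v$ and preserves $\cB'$, the inequality \eqref{vertex} still holds.

Near $v$, the alcove $\fc$ agrees with $v+\fa^+$, where $\fa^+$ is the cone on which these simple
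roots are non-negative. So \eqref{vertex} and Lemma~\ref{slope} give
$$
  (u,\xi)\le O(1)\qquad\text{for all unit vectors }u\in\fa^+\cap\fa'.
$$
Write $\xi=\xi'+\xi''$ with $\xi'\in\fa'$ and $\xi''\in\fz^\Gamma$. Fix $\xi_0\in\fa'$ with
$\alpha(\xi_0)=c_0$ for all simple $\alpha$. Then $\xi'+\xi_0\in\fa^+\cap\fa'$. Taking $u$ in its
direction, we find $\|\xi'+\xi_0\|\le O(1)$. Thus $\xi'$ is bounded.

The group $S(O_\infty)$ is central and lies in $I(\bO_L)$, and its image under $\xi(\cdot)$ is a
lattice of full rank in $\fz^\Gamma$. Multiplying $g$ and $b$ by one of its elements, we may
assume that $\xi(b)$ is bounded.

\smallskip\noindent\emph{Step 4. The Iwahori part.}
Idele classes of $\ell$ whose norm is bounded above and below lie in a compact set. So
$b\in A(O_L)\cdot I^+(\bO_L)\cdot C_0$ for a compact $C_0$. It remains to see that $I^+(\bO_L)$ is
compact modulo $I^+(O_L)$.

Let $I^+=I_1\supset I_2\supset\cdots$ be the Moy--Prasad filtration at an interior point of $\fc$.
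Each $I_j(O_L)/I_{j+1}(O_L)$ is a finite-dimensional $\ell$-vector space, and
$I_j(\bO_L)/I_{j+1}(\bO_L)$ is its tensor product with $\A_\ell$. Since $\A_\ell/\ell$ is compact,
$$
  I_j(\bO_L)=I_j(O_L)\cdot I_{j+1}(\bO_L)\cdot C_j
$$
for some compact $C_j\subset I_j(\bO_L)$. The $I_j$ shrink $t$-adically to $1$. So the infinite
product $\cdots C_3C_2C_1$ converges uniformly and is compact, and
$I^+(\bO_L)=I^+(O_L)\cdot(\cdots C_3C_2C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $M$ be a Levi subgroup of a minimal parabolic of $G$. By Lemma~\ref{natural},
$G(E_P)=G(E_P)^\natural M(E_P)$, and clearly $M(E_P)^\natural\subset G(E_P)^\natural$. So we may
replace $G$ by $M$, and assume that $G$ has no proper parabolic. By Lemma~\ref{bounded}(1), we may
also assume that the sequence $g_n$ is bounded.

Now apply Proposition~\ref{key}. As $S(O_\infty)\subset G(E_\infty)^\natural$, after passing to a
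subsequence we are reduced to the case
$$
  g_n=h_nz_n,\qquad h_n\in G(L)\text{ bounded},\qquad z_n\text{ convergent in }G(\bA_L).
$$
Since $g_n$ is $\Gamma$-invariant,
$$
  c_n(\sigma):=h_n^{-1}\sigma(h_n)=z_n\,\sigma(z_n)^{-1}.
$$
So $c_n(\sigma)\in G(L)$ converges in $G(\bA_L)$. As $O_L/t^N$ is discrete in $\bO_L/t^N$ for
every $N$, it converges $t$-adically.

The elements $a_n=h_nh_{n+1}^{-1}$ are bounded, and
$\sigma(a_n)=h_nc_n(\sigma)c_{n+1}(\sigma)^{-1}h_{n+1}^{-1}$. Hence $\sigma(a_n)-a_n\to0$ for all
$\sigma$, and the distance from $a_n$ to the matrices over $E$ tends to $0$. By Lemma~\ref{newton}
with $R=O_E$, there are $a_n'\in G(E)$ with $a_n'-a_n\to0$. Then $a_n'h_{n+1}=h_n\varepsilon_n$
with $\varepsilon_n\to1$ $t$-adically.

Put $\gamma_n=a_1'\cdots a_{n-1}'$. The sequence $\gamma_nh_n=h_1\varepsilon_1\cdots\varepsilon_{n-1}$
converges in $G(L)$. So $\gamma_ng_n=(\gamma_nh_n)z_n$ converges in $G(\bA_L)$, and hence in
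$G(\bA)$.
\end{proof}

\section{Patching}\label{spatch}

In this section $G$ is a connected reductive group over $F$.

\begin{lemma}\label{P1}
To prove Theorem~\ref{A}, it suffices to show that $\Sha_X(F,G)$ is finite when $\cX=\P^1_T$.
\end{lemma}

\begin{proof}
Each non-empty fibre of the map in Theorem~\ref{A} is in bijection with $\Sha_X$ of an inner twist
of $G$, so we only need to treat $\Sha_X$. Replace $K$ by its algebraic closure in $F$. This does
not change the scheme $\cX$ or the fields $F_P$. Then $F/K$ is separable. Indeed, in characteristic
$p$ we have $K^{1/p}=K(t^{1/p})$ and $t^{1/p}\notin F$.

Take sections $s_0,s_1$ of an ample line bundle $\mathcal L$ on $\cX$ with no common zero. They
define a finite map $\cX\to\P^1_T$. In characteristic $p$, take $m$ large and divisible by $p$,
and a section $s$ of $\mathcal L^m$ with $d(s/s_0^m)\ne0$ in $\Omega_{F/K}$. Replacing the pair by
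$(s_0^m,\,s_1^m+ts)$ makes $F/K(x)$ separable. So the Weil restriction $G'$ of $G$ to $K(x)$ is
connected reductive.

For every point $P$ of $\P^1_k$ we have $F\otimes_{K(x)}K(x)_P=\prod_{P'\mapsto P}F_{P'}$. By
Shapiro's lemma, $\Sha_X(F,G)=\Sha_{\P^1_k}(K(x),G')$.
\end{proof}

From now on $\cX=\P^1_T$, and we use the notation of \S\ref{ssadele}. Let $\Sigma$ be a finite
non-empty set of closed points of $X$, and $U=X\setminus\Sigma$. Write $R_U$ for the $t$-adic
completion of the ring of functions in $F$ that are regular along $U$, and $F_U=\Frac R_U$.
Then $F_U\subset E$, and $F_U\subset F_P$ for $P\in U$. We use two results from
\cite[Cor.~3.6 and Cor.~5.9]{HHK}:
\begin{itemize}
\item[(a)] Torsors $Z$ with points $z_U\in Z(F_U)$ and $z_P\in Z(F_P)$, $P\in\Sigma$, are
classified up to isomorphism of $Z$ by
$$
  G(F_U)\Big\backslash\prod_{P\in\Sigma}G(E_P)\Big/\prod_{P\in\Sigma}G(F_P),
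  \qquad\text{via }z_P=z_U\,g_P.
$$
\item[(b)] $\Sha_X(F,G)$ is the union of these sets of torsors, over all $\Sigma$.
\end{itemize}
Enlarging $\Sigma$ corresponds to extending $g$ by $1$. So each finitely supported
$g\in\prod_PG(E_P)$ has a class $[g]\in\Sha_X(F,G)$, and all classes arise in this way.

Recall that the variety of maximal tori of $G$ is smooth and $F$-rational
\cite[XIV.6.1]{SGA3}. The next two lemmas, and part (2) of Lemma~\ref{closure}, adapt
\cite[\S3]{GP}.

\begin{lemma}\label{chart}
There are a rational map $\varphi$ from affine $m$-space to $G$ over $F$, with $m=\dim G$, and an
integer $N$, with the following properties for every $P$.
\begin{enumerate}
\item $\varphi$ is defined on $O_P^m$, and $\varphi(O_P^m)$ contains all $g\in G(E_P)$ with
$g\equiv1\bmod t^N$.
\item $\varphi(a)\varphi(b)=\varphi(a+b+t\psi(a,b))$ for $a,b\in O_P^m$, where $\psi$ is given by
power series over $O_E$ whose coefficients tend to $0$.
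\end{enumerate}
\end{lemma}

\begin{proof}
The universal maximal torus maps to $G$ by a dominant, generically \'etale map. Its generic fibre
is a torus over a purely transcendental extension of $F$, and is a quotient of a quasi-trivial
torus by a subtorus. So there is a dominant, generically smooth rational map from an affine space
to $G$. As $F$ is infinite, this map is smooth at an $F$-point. Translating and restricting to a
linear subspace, we get $\varphi$ that is \'etale at $0$, with $\varphi(0)=1$. Apply the inverse
function theorem over $E$, and rescale the coordinates by a large power of $t$.
\end{proof}

\begin{lemma}\label{locconst}
For fixed $\Sigma$, the class $[g]$ is a locally constant function of
$g\in\prod_{P\in\Sigma}G(E_P)$ for the $t$-adic topology.
\end{lemma}

\begin{proof}
We first show that $G(F_U)\cdot\prod_{P\in\Sigma}G(F_P)$ contains a neighbourhood of $1$. Since
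$H^1(\P^1_k,\mathcal O)=0$, we have $R_U+\prod_{P\in\Sigma}R_P=\prod_{P\in\Sigma}O_P$. So for any
$c_P\in O_P^m$, successive approximation solves
$$
  a+b_P+t\psi(a,b_P)=c_P\qquad(P\in\Sigma)
$$
with $a\in R_U^m$ and $b_P\in R_P^m$. Then $\varphi(c_P)=\varphi(a)\varphi(b_P)$, as required.

Now let $(Z,z_U,z_P)$ correspond to $g$, and apply this to the reductive group $G'$ of
automorphisms of $Z$. For $g'$ close to $g$, define $\varepsilon_P\in G'(E_P)$ by
$\varepsilon_Pz_P=z_Ug_P'$. These elements are close to $1$, so $\varepsilon_P=\alpha\beta_P$ with
$\alpha\in G'(F_U)$ and $\beta_P\in G'(F_P)$. The points $\alpha^{-1}z_U$ and $\beta_Pz_P$ show
that $[g']$ is also the class of $Z$.
\end{proof}

Let $D_P$ be the $t$-adic closure of $G(F_P)$ in $G(E_P)$. By (a) and Lemma~\ref{locconst},
\begin{equation}\label{coset}
  \text{the class $[g]$ depends only on the cosets }g_PD_P.
\end{equation}

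\begin{lemma}\label{closure}
\leavevmode
\begin{enumerate}
\item $D_P$ contains $G(E_P)^\natural$.
\item $D_P$ contains all $g\equiv1\bmod t^N$, with $N$ independent of $P$.
\item $\bigcup_UG(F_U)$ is dense in $G(E)$.
\item If $d_n\to1$ in $G(\bA)$, then for large $n$ we have $d_{n,P}\in D_P$ for all $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda$ be a cocharacter of $G$ over $E_P$, and $a\in E_P^\times$. Choose a maximal
$E_P$-torus through $\lambda$. The $F_P$-points of the variety of maximal tori are dense in its
$E_P$-points, and the orbit maps of $G(E_P)$ on it are open. So there are $\varepsilon\in G(E_P)$,
arbitrarily close to $1$, such that $\lambda'=\varepsilon\lambda\varepsilon^{-1}$ lands in a torus
$A'$ defined over $F_P$.

The cocharacter $\lambda'$ is defined over a finite separable extension $F'$ of $F_P$ inside $E_P$.
Composing with the norm gives a homomorphism from the Weil restriction of $\G_{m,F'}$ to $A'$. It
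sends $(a,1,\dots,1)\in(F'\otimes_{F_P}E_P)^\times$ to $\lambda'(a)$. As $F'$ is dense in
$F'\otimes_{F_P}E_P$, we get $\lambda'(a)\in D_P$. Letting $\varepsilon\to1$ gives
$\lambda(a)\in D_P$.

(2) This follows from Lemma~\ref{chart}(1), as $F_P\cap O_P$ is dense in $O_P$.

For (3) and (4), let $f_j$ be equations of $G$ in the space of matrices, and $\Phi\subset F$ the
finite set of Lemma~\ref{newton}. Choose $\delta\in T[x]$, non-zero mod $t$, with
$\Phi\subset K[x,1/\delta]$. Let $\Sigma_0$ consist of $\infty$ and the zeros of $\delta$ on $X$.

(3) Approximate a point of $G(E)$ by a matrix over $F$. Its entries lie in $R_U[1/t]$ for some $U$
disjoint from $\Sigma_0$. Since $R_U[1/t]\cap O_E=R_U$, Lemma~\ref{newton} applies with $R=R_U$ and
$a=t$.

(4) Put $\delta_P=1$ for $P\notin\Sigma_0$. For $P\in\Sigma_0$, choose $\delta_P\in R_P\setminus tR_P$
with $x,1/\delta\in R_P[1/\delta_P]$. Fix $c$ such that $\Phi\subset(t\delta_P)^{-c}R_P$ for all $P$,
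and all $d_n^{\pm1}$ have entries in $t^{-c}\bO$.

Let $N_1$ be large. The product of the ideals $\delta_P^{N_1}R_P$ has open image in
$\bO/t^{N_1+c}$. So for large $n$ and all $P$ there are matrices $y_P$ with
$$
  d_{n,P}\equiv y_P\bmod t^{N_1}O_P,\qquad y_P\equiv1\bmod t^{-c}\delta_P^{N_1}R_P.
$$
As $f_j(d_{n,P})=f_j(1)=0$, there is $c'$, independent of $N_1$, $n$ and $P$, such that
$$
  f_j(y_P)\>\in\>t^{N_1-c'}O_P\>\cap\>\delta_P^{N_1-c'}R_P[1/t]\>=\>(t\delta_P)^{N_1-c'}R_P.
$$
Apply Lemma~\ref{newton} with $R=R_P$ and $a=t\delta_P$. If $N_1$ is large enough, it gives
$y_P'\in G(F_P)$ with $y_P'\equiv d_{n,P}\bmod t^{N+c}O_P$. Then $d_{n,P}^{-1}y_P'\equiv1\bmod t^N$,
and $d_{n,P}\in D_P$ by (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{P1}, we may take $\cX=\P^1_T$. Suppose that $g_1,g_2,\dots$ are finitely supported,
with pairwise distinct classes $[g_n]$. Apply Theorem~\ref{C}. The group $G(E_P)^\natural$ is normal,
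so $[r_ng_n]=[g_n]$ by \eqref{coset} and Lemma~\ref{closure}(1). Thus we may assume that
$\gamma_ng_n$ converges in $G(\bA)$. By Lemma~\ref{closure}(3), after multiplying $\gamma_n$ on the
left by an element that is $1$ mod $t^n$, we may also assume that $\gamma_n\in\bigcup_UG(F_U)$.

The elements $d_n=(\gamma_ng_n)^{-1}\gamma_{n+1}g_{n+1}$ tend to $1$. By Lemma~\ref{closure}(4),
there is $n$ with $d_{n,P}\in D_P$ for all $P$. Choose $\Sigma$ containing the supports of $g_n$ and
$g_{n+1}$, and so large that $\gamma_n,\gamma_{n+1}\in G(F_U)$. Restricting all families to $\Sigma$
and using (a) and \eqref{coset}, we get
$$
  [g_n]=[\gamma_ng_n]=[\gamma_ng_nd_n]=[\gamma_{n+1}g_{n+1}]=[g_{n+1}],
$$
a contradiction.
\end{proof}

\section{Unipotent groups}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $f=x+x^{q+p+1}$ and $\Psi(u,v)=u+tu^q+fv^q$. Over $\bar F$, in the coordinates $u$ and
$w=t^{1/q}u+f^{1/q}v$, the equation of $G$ is $u=-w^q$. So $G$ is a form of $\G_a$. The homomorphism
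$\Psi\colon\G_a^2\to\G_a$ is smooth and surjective, so $H^1(F',G)=F'/\Psi(F'\times F')$ for every
field $F'\supset F$. Consider the homomorphism
$$
  T\longrightarrow H^1(F,G),\qquad a\mapsto c_a=a^qx^{1-q}.
$$
We show that it lands in $\Sha_X(F,G)$ and is injective.

\emph{Local triviality.} For any $P\in X$, the map $u\mapsto u+tu^q$ is surjective on
$\widehat{\mathcal O}_{\cX,P}$, by Hensel's lemma. If $P$ is not the point $x=0$, then $c_a$ lies in
this ring. If it is, then $c_a-\Psi(0,a/x)=-a^qx^{p+1}$ does.

\emph{Injectivity.} Suppose $\Psi(u,v)=c_a$ with $u,v\in F$. Applying $\partial/\partial t$ gives
$\partial u/\partial t=-u^q$. This derivation preserves $K[x]$ and $K[1/x]$, so it raises the order
of a pole on $\P^1_K$ by at most $1$. As $q\ge4$, the function $u$ has no poles, and $u\in K$.
Now applying $\partial/\partial x$ gives
$$
  (1+x^{p+1})^p\,(xv)^q=a^q.
$$
If $a\ne0$, then $1+x^{p+1}$ is a $p$th power in $F$. This is false, as its derivative is $x^p$.
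So $a=0$.
\end{proof}

\section{Appendix. Approximation and boundedness}

The first lemma is a standard form of Newton's method, as used by Tougeron and Elkik.

\begin{lemma}\label{newton}
Let $Z$ be a smooth closed subscheme of affine $m$-space over a field $F_0$, with ideal generated by
$f_1,\dots,f_r$. There is a finite set $\Phi\subset F_0$, containing the coefficients of the $f_j$,
such that for all $c,N\ge1$ there is $N'$ with the following property.

Let $R$ be a domain with $F_0\subset\Frac R$, which is $a$-adically complete for some $a\ne0$, and
suppose $\Phi\subset a^{-c}R$. Then every $y\in a^{-c}R^m$ with all $f_j(y)\in a^{N'}R$ is congruent
modulo $a^NR$ to a point of $Z(\Frac R)$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal of $Z$. By smoothness, $F_0[y]/\mathcal I^2\to F_0[y]/\mathcal I$ has
an algebra section. So there is a polynomial map $\pi$ with
$$
  \pi(y)=y+\sum_jA_j(y)f_j(y),\qquad f_i(\pi(y))=\sum_{j,l}B_{ijl}(y)f_j(y)f_l(y).
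$$
Let $\Phi$ consist of the coefficients of the $f_j$, $A_j$ and $B_{ijl}$. On $a^{-c}R^m$, the $A_j$
and $B_{ijl}$ take values in $a^{-c'}R$, with $c'$ depending only on $c$ and their degrees. With
$N'=N+c'$, the iterates of $y$ under $\pi$ converge to the required point.
\end{proof}

In the rest of this section, $G\subset\SL_n$ is connected reductive over $E$.

\begin{lemma}\label{natural}
Let $E'\supset E$ be a field, and $Q=MU$ a parabolic subgroup of $G_{E'}$, with Levi subgroup $M$
and unipotent radical $U$. Then $U(E')\subset G(E')^\natural$ and $G(E')=G(E')^\natural M(E')$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a cocharacter that defines $Q$, and $s=\lambda(t)$. The group $U$ has a central
filtration by vector groups on which $s$ acts by positive powers of $t$. So
$v\mapsto(vsv^{-1})s^{-1}$ is bijective on $U(E')$, and this gives the first claim. The second
follows from $G(E')=U(E')U^-(E')Q(E')$, where $U^-$ is the opposite radical
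\cite[XXVI.5.2]{SGA3}.
\end{proof}

We use two theorems of Guo \cite[Thm.~1.3, Prop.~1.6]{Guo}. Let $W$ be a Henselian valuation ring,
of any rank, with fraction field $\Omega$, and let $H$ be a reductive group scheme over $W$.
\begin{itemize}
\item[(G1)] The map $H^1(W,H)\to H^1(\Omega,H)$ is injective.
\item[(G2)] If $H$ contains no $\G_{m,W}$, then $H(W)=H(\Omega)$.
\end{itemize}

\begin{lemma}\label{bounded}
\leavevmode
\begin{enumerate}
\item There is $c$ such that, for every $P$, every coset of $G(E_P)^\natural$ in $G(E_P)$ contains
a matrix with entries in $t^{-c}O_P$.
\item Suppose $G$ has no proper parabolic, and let $S$ be its maximal split central torus. Let $L/E$
be finite Galois and $B\subset G(L)$ bounded. Then there is a bounded $B'\subset G(L)$ with
$$
  \{h\in G(L)\mid h^{-1}\sigma(h)\in B\text{ for all }\sigma\in\Gal(L/E)\}\>\subset\>S(E)\,B'.
$$
\end{enumerate}
\end{lemma}

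\begin{proof}
Let $\Omega$ be a non-principal ultraproduct of a sequence of fields, each equal to $E$ or to some
$E_P$. Let $W\subset\Omega$ consist of the classes of sequences whose valuations are bounded below.
It is a coarsening of the ultraproduct of the valuation rings. So it is a Henselian valuation ring,
and it contains $E$.

Let $Q=MU$ be a minimal parabolic of $G_W$, and $S_M$ the maximal split central torus of $M$. Since
$Q\backslash G$ is proper and $G(W)$ surjects onto its $W$-points \cite[XXVI.5.2]{SGA3}, we have
$G(\Omega)=Q(\Omega)G(W)$. The group $M/S_M$ contains no $\G_{m,W}$. By (G2) and Hilbert's
Theorem~90, $M(\Omega)=S_M(\Omega)M(W)$. Thus
\begin{equation}\label{ultra}
  G(\Omega)=U(\Omega)\,S_M(\Omega)\,G(W).
\end{equation}

(1) Suppose the claim fails. Choose $g_i\in G(E_{P_i})$ whose coset has no matrix with entries in
$t^{-i}O_{P_i}$, and let $\Omega$ be an ultraproduct of the $E_{P_i}$. By \eqref{ultra} and
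Lemma~\ref{natural}, $(g_i)\in G(\Omega)^\natural G(W)$. An element of $G(\Omega)^\natural$ is a
finite product of values of cocharacters. By \L o\'s's theorem, it comes from a sequence of elements
of the groups $G(E_{P_i})^\natural$. So infinitely many of the cosets have representatives with a
common bound, a contradiction.

(2) Suppose the claim fails. Choose $h_i$ in the left-hand side such that $S(E)h_i$ has no matrix with
entries in $t^{-i}O_L$. Let $\Omega$ be an ultrapower of $E$, and $h=(h_i)\in G(\Omega\otimes_EL)$.
The cocycle $h^{-1}\sigma(h)$ takes values in $G(W\otimes_EL)$. It defines a $G$-torsor over $W$ that
is trivial over $\Omega$. By (G1) this torsor is trivial, so $h\in G(\Omega)\,G(W\otimes_EL)$.

By \L o\'s's theorem, $G_\Omega$ has no proper parabolic, and its maximal split central torus is
$S_\Omega$. So \eqref{ultra} reads $G(\Omega)=S(\Omega)G(W)$. Therefore
$h\in S(\Omega)\,G(W\otimes_EL)$, which contradicts the choice of the $h_i$.
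\end{proof}

\end{document}
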